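\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,microtype,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\err}{err}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\str}[1]{\langle #1\rangle}

\title{Streaming Pattern Matching with $d$ Wildcards in Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pattern of length $m$ with $d$ wildcards is preprocessed, and then a text of length $n$ is read once. Each occurrence of the pattern has to be reported as soon as it ends. The known algorithms for this problem use about $d\log m$ words of space or more, and $O(\log m)$ words when $d=0$.

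We give two randomized algorithms and a lower bound. The first algorithm uses $O(d+\log m)$ words and $O(\log^{1+\varepsilon}(d+2))$ worst-case time per character. The second uses $O(d+\log m/\log\log m)$ words and polylogarithmic time per character. The lower bound shows that the latter space is optimal when $2m\le n\le m^{O(1)}$ and $d\le m^{1-\Omega(1)}$. Both bounds are new already for $d=0$: for such $n$, exact streaming pattern matching with error probability $1/\mathrm{poly}(n)$ has space complexity $\Theta(\log^2 m/\log\log m)$ bits.
\end{abstract}

\section{Introduction}
We study \emph{pattern matching with $d$ wildcards} (PMDW). The input is a text $T$ of length $n$ over $\Sigma=\{1,\dots,n\}$ and a pattern $P$ of length $m\le n$ over $\Sigma\cup\{?\}$ in which the \emph{wildcard} $?$ appears $d$ times. The pattern \emph{occurs} at position $c$ if $P[i]\in\{T[c+i],?\}$ for all $0\le i<m$. The task is to find all occurrences.

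\paragraph{The streaming model.}
The algorithm first preprocesses $P$, with no limit on resources. It then receives $T$ character by character, and after each character it must say whether an occurrence has just ended. Everything that it keeps while reading $T$, including information on $P$, counts as space. We use a RAM with words of $\Theta(\log n)$ bits. The input does not depend on the random choices. An algorithm succeeds \emph{with high probability} if all of its answers are correct with probability at least $1-n^{-\gamma}$, for a prescribed constant $\gamma>0$.

\paragraph{Related work.}
For $d=0$, Porat and Porat~\cite{PP09} showed that $O(\log m)$ words suffice (see also~\cite{EJS10}), and Breslauer and Galil~\cite{BG14} reduced the time to $O(1)$ per character. To our knowledge this space bound has not been improved, and no lower bound of $\omega(1)$ words was known. Clifford et al.~\cite{CJPS11} list the gap as an open problem. Algorithms that record all partial matches are known to need $\Omega(\log^2m)$ bits; see~\cite[Section~6]{CKP19}.

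The streaming version of PMDW was introduced by Golan, Kopelowitz and Porat~\cite{GKP}. Their main theorem gives $O(d\log m)$ words and $O(d+\log m)$ time per character. They also obtain $\tilde O(d^{1+\delta})$ words with $\tilde O(d^{1-\delta})$ amortized time, where $\tilde O$ hides polylogarithmic factors. The same authors later reached $\tilde O(d)$ words and $\tilde O(1)$ time~\cite{GKP18}. The $k$-mismatch algorithm of Clifford, Kociumaka and Porat~\cite{CKP19} solves PMDW with $O(d\log\frac md)$ words and $\tilde O(\sqrt d)$ time. If $O(m)$ words are allowed, then $O(\log^2m)$ time per character is possible~\cite{CEPP11}. Offline, the problem takes $O(n\log m)$ time~\cite{CH02,Kalai02}.

\subsection{New results}
Our first theorem turns the factor $\log m$ in the space of~\cite{GKP} into an additive term. Its running time does not depend on $m$.

\begin{theorem}\label{thm:fast}
For every constant $\varepsilon>0$, streaming PMDW can be solved with high probability in $O(d+\log m)$ words of space and $O(\log^{1+\varepsilon}(d+2))$ worst-case time per character.
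\end{theorem}

One might expect $d+\log m$ words to be optimal. This is false, and the next two theorems identify the correct additive term.

\begin{theorem}\label{thm:small}
Streaming PMDW can be solved with high probability in $O(d+\log m/\log\log m)$ words of space and $\polylog n$ worst-case time per character.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\gamma>0$ be a constant and let $2d\le m\le n/2$. Every streaming algorithm for PMDW that succeeds with probability $1-n^{-\gamma}$ uses
\[
\Omega\Big(d\log\frac md+\frac{\log n\,\log m}{\log\log n}\Big)
\]
bits of space, even over a binary alphabet. (The first term is $0$ when $d=0$.)
\end{theorem}

\begin{corollary}
If $2m\le n\le m^{O(1)}$ and $0\le d\le m^{1-\Omega(1)}$, then the space complexity of streaming PMDW is $\Theta(d+\log m/\log\log m)$ words.
\end{corollary}

For $d=0$ the bounds match for all $2m\le n\le 2^{\polylog m}$. We do not claim optimality outside these ranges, in particular for $d=m^{1-o(1)}$, and we prove no lower bound on the time.

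\subsection{Algorithmic Overview}
As in~\cite{PP09,BG14,GKP}, every text position is a \emph{candidate} that is tested against longer and longer prefixes of $P$.

\paragraph{Overview of the algorithm for Theorem~\ref{thm:fast}.}
In~\cite{GKP}, a candidate that is not stored in an arithmetic progression is charged to a wildcard that hides the end of a periodic part of the text. One wildcard may be charged at each of $\log m$ scales. We keep this charging idea, but inside periodic parts of $P$ we test the candidates once per period. Then a periodic part of the text can charge a distant wildcard only if it reaches almost to the current position, and this implies that each wildcard is charged $O(1)$ times. The running time comes from a rolling fingerprint that ignores the wildcards and satisfies a linear recurrence of order $d+1$.

\paragraph{Overview of the algorithm for Theorem~\ref{thm:small}.}
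We let the prefixes grow by a factor $K=\log^{\Theta(1)}m$ instead of $2$. Each prefix is then the previous one followed by at most $K$ strings, and we recognize these strings by hash values of about $(\log n)/K$ bits. Such short values do cause mistakes, but we can keep the number of mistakes small. Many prefixes therefore share one sparse recovery sketch, from which the mistakes are found later. The sketch can be decoded only after all the strings have appeared again. We arrange that an occurrence of $P$ supplies these appearances before it has to be reported.

\paragraph{Overview of the proof of Theorem~\ref{thm:lower}.}
The text ends with $\Omega(\log m/\log\log n)$ nested false starts of $P$. The algorithm cannot remember enough about $P$ to see that they are false, so it has to store $\Omega(\log n)$ bits about each one. These costs might fail to add up, since the bits could be masked by older memory contents. Repeating each false start a random number of times rules this out.

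\section{Preliminaries}
Logarithms are binary. We write $S[i..j)$ for $S[i]\cdots S[j-1]$. A string is \emph{solid} if it has no wildcards. \emph{Time $t$} is the moment at which $T[0..t)$ has been read.

\subsection{Periods}
An integer $\rho\ge1$ is a \emph{period} of a solid string $S$ if $S[i]=S[i+\rho]$ whenever both sides are defined. The smallest period is $\per(S)$. Two copies of $S$ in a string are at least $\per(S)$ apart. If two substrings with period $\rho$ overlap in at least $\rho$ positions, then their union has period $\rho$.

\begin{lemma}\label{lem:fw}
If $S$ has period $\rho$, and a substring of $S$ of length at least $\rho+\rho'$ has period $\rho'$, then $\gcd(\rho,\rho')$ is a period of $S$.
\end{lemma}
\begin{proof}
The substring has period $\gcd(\rho,\rho')$ by the theorem of Fine and Wilf~\cite{FW65}. Every character of $S$ equals a character of the substring whose position is congruent modulo $\rho$.
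\end{proof}

\subsection{Fingerprints}
Fix a power of two that is a sufficiently large polynomial in $n$. By Linnik's theorem there is a prime $p\le n^{O(1)}$ congruent to $1$ modulo this number. So $\F_p$ supports fast Fourier transforms. For a random $r\in\F_p$, the Karp--Rabin fingerprint~\cite{KR87} of a solid string is $\phi(S)=\sum_iS[i]r^{|S|-1-i}$. It satisfies $\phi(UV)=r^{|V|}\phi(U)+\phi(V)$. With high probability, distinct solid substrings of $P$ and $T$ have distinct fingerprints, and we assume this from now on. If an unlikely event makes an algorithm exceed its time or space bound, then the algorithm stops.

\section{A Generic Algorithm}\label{sec:generic}
The framework follows~\cite{GKP}. The \emph{age} of a candidate $c$ at time $t$ is $t-c$. The interval $[0,m)$ is partitioned into \emph{stages}. A stage $[a,b)$ receives \emph{marks}, where a mark at time $t$ stands for the candidate $c=t-a$. The mark is \emph{genuine} if $P[0..a)$ occurs at $c$. The stage \emph{passes} $c$ by sending a mark to the next stage at time $c+b$. The first stage receives a mark at every time.

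\paragraph{Pieces.}
A \emph{piece with step $q$} is a stage $[i,j)$ such that $P[i..j)$ is a power of a solid string $Q$ of length $q$, or is a single wildcard (then $q=1$). The piece is \emph{plain} if $q=j-i$. Its \emph{checkpoints} are $i,i+q,\dots,j$. The checkpoint of a candidate $c$ is the largest checkpoint $x$ that does not exceed its age, and its \emph{frontier} is $c+x$. The candidate is \emph{alive} in the piece if its age is in $[i,j)$ and $P[0..x)$ occurs at $c$.

\paragraph{Chains.}
A piece stores its candidates as maximal progressions $c,c+q,c+2q,\dots$, which we call \emph{chains}. All members of a chain have the same frontier $f$. A chain is represented by its two ends, $f$, and $\phi(T[0..f))$. At time $f+q$ we test whether $T[f..f+q)$ matches $Q$, using the stored values $\phi(Q)$ and $r^q$. If not, the chain is deleted. Otherwise its frontier advances, and a member of age $j$, if there is one, is removed and passed. After the tests, an arriving candidate $c$ joins the chain that ends with $c-q$, or else starts a new chain.

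Thus a piece passes a received candidate $c$ if and only if $T[c+i..c+j)$ matches $P[i..j)$. It takes $O(1)$ words, plus $O(1)$ words per chain. If it receives exactly the genuine marks, then it holds exactly its alive candidates.

\section{The Partitioning}\label{sec:partition}
A \emph{level} is an interval $[a,b)$ with $1\le a<b\le m$ of one of two kinds. In a \emph{short} level, $b=\min(2a,m)$. In a \emph{long} level, $a$ is even, $b\ge2a$, and $P[a/2..b)$ is solid with a period of at most $a/4$. We are also given an integer $D\ge1$ such that distinct occurrences of $P[0..a)$ are always at least $D$ apart. Long levels are used only with $D=1$.

Let $e$ be the number of wildcards at positions in $[a/2,b)$. Let $v=P[u..u+|v|)$ be a longest solid substring whose positions lie in $[a/2,a)$. Then $a=O((e+1)(|v|+1))$. If $v$ is empty, we cut the level into $O(e+1)$ pieces of length one. Otherwise put
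\[
\rho=\per(v),\qquad q=\rho\ceil{D/\rho}.
\]
Let $\beta\ge u$ be the first position with $P[\beta]\notin\{?,\,v[(\beta-u)\bmod\rho]\}$, or $\beta=\infty$ if there is none. Each wildcard of the level is a piece, and so is the position $\beta$ if it lies in the level. Each remaining maximal interval to the right of $\beta$ is a plain piece. Each remaining maximal interval to the left of $\beta$ has period $\rho$. We cut it into a piece with step $q$ and a plain piece shorter than $q$, omitting empty pieces. This gives $O(e+1)$ pieces.

Let $c$ be alive in the level, with checkpoint $x$. If $T[c+u..c+x)$ has period $\rho$ then $x\le\beta$, since this string begins with $v$. Hence:
\begin{itemize}
\item[$(*)$] If $T[c+u..c+x)$ has period $\rho$, then the piece of $c$ has step at most $q$. The step is exactly $q$ if the piece is longer than $q$.
\end{itemize}

\begin{lemma}\label{lem:chains}
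Any $\ell$ disjoint levels have $O(d+\ell)$ pieces. At any time, the alive candidates of these pieces form $O(d+\ell)$ chains.
\end{lemma}
\begin{proof}
A long level has $e=0$, and a wildcard at position $w$ is counted by a short level only if $w/2<a\le2w$. So the values $e$ sum to $O(d)$, which bounds the number of pieces.

Fix a time $t$. A \emph{pair} consists of two consecutive alive candidates $c<c'$ of one piece. It is \emph{broken} if $s=c'-c$ is not the step of the piece. The number of chains is at most the number of pieces plus the number of broken pairs.

Consider a level that contains a pair; its string $v$ is nonempty. Let $\hat c$ be its largest alive candidate. Let $T[L+1..R)$, the \emph{run} of the level, be the maximal substring of $T[0..t)$ with period $\rho$ that contains the copy of $v$ at $\hat c+u$. Call a pair \emph{tame} if $\rho\mid s$ and $s<R-L$.

\begin{claim}
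All but $O(e+1)$ pairs of the level are tame.
\end{claim}
\begin{proof}
In a short level, at most $2a/|v|=O(e+1)$ pairs have $s>|v|/2$. For any other pair $s$ is a period of $v$, so $\rho\mid s$ by Lemma~\ref{lem:fw}, and $s\le|v|<R-L$.

In a long level $v=P[a/2..a)$ and $q=\rho\le a/4$. By Lemma~\ref{lem:fw}, $\rho$ is a period of $P[a/2..b)$. An alive candidate $c$ has a frontier $f>t-\rho\ge\hat c+a-\rho$. So $T[c+u..f)$ has period $\rho$ and overlaps the copy of $v$ at $\hat c+u$ in at least $\rho$ positions. It therefore lies in the run. The two copies of $v$ that belong to a pair thus lie in the run, which gives $s<R-L$. Moreover $\rho\mid s$, since otherwise $s\bmod\rho$ would be a period of $v$.
\end{proof}

Take a tame pair and let $x$ be the checkpoint of $c'$. Then $P[0..x)$ occurs at both $c$ and $c'$.

\smallskip\noindent\textbf{Case 1: $R<c'+x$.}
Here $R<t$, so $T[R]\ne T[R-\rho]=T[R-s]$. The character $P[R-c']$ matches both $T[R]$ and $T[R-s]$, so it is a wildcard. Also $R-c'\ge R-\hat c\ge a/2$. There are at most $e$ such pairs.

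\smallskip\noindent\textbf{Case 2: $c'+x\le R$ and $L<c$.}
Now $T[c..c'+x)$ lies in the run, so $P[0..x)$ occurs at $c+\rho$. Hence $\rho\ge D$ and $q=\rho$. The piece holds two candidates at distance at least $q$, so by $(*)$ its step is $\rho$. Thus $c$, $c+\rho$ and $c'$ have the same frontier $f=c'+x$. Since $T[c+\rho..f)$ is a prefix of $T[c..f)$, the candidate $c+\rho$ is alive. So $c'=c+\rho$, and the pair is not broken.

\smallskip\noindent\textbf{Case 3: $c'+x\le R$ and $c\le L$.}
Here $T[L]\ne T[L+\rho]=T[L+s]$. Put $w=L-c=L+s-c'<x$. The character $P[w]$ matches both $T[L]$ and $T[L+s]$, so it is a wildcard. At most $e$ pairs have $w\ge a/2$. Candidates of the level are at least $\max(\rho,D)\ge q/2$ apart, so at most six pairs have $w<3q$. Every other pair has $3q\le w<a/2$, and we \emph{charge} it to $w$.

\begin{claim}
Over all levels, each wildcard is charged at most once.
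\end{claim}
\begin{proof}
For a charged pair $L=c+w<c'+u$, so $T[c'+u..c'+x)$ lies in the run. By $(*)$ we get $R\ge c'+x>t-q$. Also $L\le t-a+w<t-w$. So the run contains the positions $t-w,\dots,t-q$.

Suppose that $w$ is charged by two pairs, whose levels have parameters $\rho,q$ and $\rho',q'$. The two runs share more than $w-\max(q,q')\ge\rho+\rho'$ positions. By Lemma~\ref{lem:fw}, both have period $\gcd(\rho,\rho')$. Their smallest periods are $\rho$ and $\rho'$, so $\rho=\rho'$ and the runs coincide. Hence both pairs start with the same candidate $L-w$, and they are equal.
\end{proof}

Each level has $O(e+1)$ broken pairs that are not charged, and at most $d$ pairs are charged.
\end{proof}

\section{The Algorithm of Theorem~\ref{thm:fast}}
Short levels with $D=1$ already give $O(d+\log m)$ words and $O(d+\log m)$ time per character. To reduce the time we treat an approximately periodic prefix and a short suffix of $P$ separately, as is done for mismatches in~\cite{CFPSS16,CKP19}. In this section
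\[
D=d+\ceil{\log m},\qquad\theta=\log^{1+\varepsilon}(d+2).
\]

\subsection{Fingerprints with Wildcards}
The following is a worst-case form of the online multiplication methods of Fischer and Stockmeyer~\cite{FS74} and van der Hoeven~\cite{Hoeven07}. A proof is in Appendix~\ref{app:conv}.

\begin{lemma}\label{lem:conv}
Let $f\in\F_p[z]$ be a fixed polynomial of degree at most $d$, and let the coefficients of a series $X$ arrive in order. Using $O(d+1)$ words, we can output the $i$th coefficient of $fX$ within $O(\theta)$ time of the arrival of the $i$th coefficient of $X$.
\end{lemma}

Like Kalai~\cite{Kalai02}, we compare random weighted sums in which the wildcards have weight zero. We choose weights that satisfy a short recurrence.

\begin{lemma}\label{lem:roll}
Let $U$ be a pattern of length $h\le n$ with at most $d$ wildcards, and let $X$ be a text of length at most $n$. Suppose that step $i$ supplies both $X[i]$ and $X[i-h]$, the latter being $0$ if $i<h$. Then, with high probability, the occurrences of $U$ can be reported as they end, using $O(d+1)$ words and $O(\theta)$ time per step.
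\end{lemma}
\begin{proof}
Let $A(j)=\prod_w(h-1-j-w)$, where $w$ ranges over the wildcard positions of $U$. For $0\le j<h$, we have $A(j)=0$ in $\F_p$ exactly when $U[h-1-j]=\,?$. We compare
\[
F_i=\sum_{0\le j<h}A(j)r^jX[i-j]\qquad\text{with}\qquad\sum_{0\le j<h}A(j)r^jU[h-1-j].
\]
The two are equal if an occurrence ends at $i$. Otherwise their difference is a nonzero polynomial in $r$, which vanishes with probability at most $h/p$.

Let $W(z)=\sum_{j<h}A(j)r^jz^j$ and $G(z)=(1-rz)^{d+1}$, so that $F=WX$ as series. For $d<j<h$, the coefficient of $z^j$ in $GW$ is $r^j$ times a $(d+1)$st finite difference of $A$, which is zero. Hence $GW=V_0+z^hV_1$ with $\deg V_0,\deg V_1\le d$, and
\[
F=\frac{1-G}{z}\cdot zF+V_0\cdot X+V_1\cdot z^hX.
\]
At step $i$ the $i$th coefficients of $zF$, $X$ and $z^hX$ are known. Three applications of Lemma~\ref{lem:conv} give $F_i$.
\end{proof}

\subsection{Patterns with a Small Approximate Period}
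Let $\dis_\rho(U)$ be the number of positions $i\ge\rho$ with $U[i]\ne U[i-\rho]$, where $?$ is treated as an ordinary symbol.

\begin{lemma}\label{lem:head}
Let $H$ be a prefix of $P$ of length $h>D$, and suppose that $\dis_\rho(H)\le2d+1$ for some $\rho\le D$. Then the occurrences of $H$ in $T$ can be reported as they end, using $O(D)$ words and $O(\theta)$ time per character.
\end{lemma}
\begin{proof}
Let $h'=\floor{h/2}$. For each multiple $y$ of $h'$, a separate process finds the occurrences that start in $[y,y+h')$. Only $O(1)$ processes run at once. Call a position $i\ge y$ a \emph{record} if $i<y+\rho$ or $T[i]\ne T[i-\rho]$. An occurrence of $H$ contains at most $N=\rho+4d+1$ records.

While it reads $T[y..y+h')$, the process keeps the last $N$ records and their characters in a queue. When a record $i$ is evicted, $T[i]$ is written to entry $i\bmod\rho$ of two arrays. Let $i^*$ be the last evicted record, or $y-1$ if there is none. No occurrence starts in $[y,i^*]$, as it would contain $N+1$ records. From position $y+h'$ on, records are appended and none is evicted. If more than $N$ are appended, then no further occurrence is possible and the process stops.

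A cursor can now scan the positions $y,y+1,\dots$ with one of the arrays. At position $i$ it overwrites entry $i\bmod\rho$ if $i$ is in the queue, and then it outputs that entry. This takes $O(1)$ time per position, and produces a string that agrees with $T$ after $i^*$. Two cursors at distance $h$ supply the input of Lemma~\ref{lem:roll}; matches that start at or before $i^*$ are ignored. The structure of that lemma is initialized during the first $h'=\Omega(D)$ steps. Afterwards it advances by two positions per arriving character until it catches up. This happens by time $y+h$, when its first answer is due.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fast}}
If $m\le4D$, we store the last $m$ characters and apply Lemma~\ref{lem:roll}. Otherwise write $P=P'P''$ with $|P''|=2D$, and find $P''$ in this way. It remains to find each occurrence of $P'$ with a delay of at most $2D$.

Let $H$ be the shortest prefix of $P'$ such that $\dis_s(H)>2d$ for all $1\le s\le D$. If there is none, let $H=P'$. In both cases Lemma~\ref{lem:head} applies to $H$, so we are done if $H=P'$. Otherwise the occurrences of $H$ are more than $D$ apart. Indeed, two occurrences at distance $s$ force $H[i]=H[i-s]$ whenever neither is a wildcard, and so $\dis_s(H)\le2d$. We cover $[|H|,|P'|)$ by $O(\log m)$ short levels of the pattern $P'$, with parameter $D$, and give the occurrences of $H$ to the first piece. By Lemma~\ref{lem:chains} there are $O(D)$ pieces and chains.

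Divide time into blocks of length $D$. During a block we only store the fingerprints $\phi(T[0..t))$ and the occurrence of $H$, if there is one. During the next block we simulate the pieces on this data, one piece after another. Within a block at most one candidate enters each piece. Each chain is tested at most once, since every piece is plain or has step at least $D$. So a piece is simulated in time linear in one plus its number of chains. The total is $O(D)$ per block, which we spread evenly over the next block. The delay is less than $2D$. \qed

\section{The Algorithm of Theorem~\ref{thm:small}}
By Theorem~\ref{thm:fast} we may assume that $d<\log m$ and that $m$ is large. Let $K=\Theta(\log^{1/6}m)$ be a power of two, and put
\[
M=2^{\ceil{(\log m)/K}},\qquad\lambda=\ceil{50(\log n)/K}.
\]
Then $M\ge K\log m$ and $\lambda\ge25\log M$. Moreover, $O(K)$ items of $O(\lambda)$ bits fit in $O(1)$ words.

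\subsection{Sparse Stages and Tiers}
The first stage is the piece $[0,1)$. The rest is built in \emph{rounds}, starting from $x=1$ and continuing while $x<m$. All levels have $D=1$.
\begin{enumerate}
\item If $2x>m$ or $P[x..2x)$ has a wildcard, add the short level that starts at $x$, and double $x$.
\item Otherwise let $b\le\min(Kx,m)$ be the largest power of two such that $P[x..b)$ is solid. Let $a$ be the smallest power of two in $(x,b]$ with $\per(P[x..a))\ge2x$, or $a=b$ if there is none. If $a\le16x$, cover $[x,a)$ by short levels. If not, cover it by the long level $[8x,a/2)$ and four short levels; this is allowed because $\per(P[x..a/2))<2x$. If $a<b$, add the \emph{sparse stage} $[a,b)$ with \emph{base} $x$. Continue with $x=b$.
\end{enumerate}
At most $d+1$ rounds are of the first type. A round of the second type multiplies $x$ by $K$, or is followed by a round of the first type, or is last. So there are $O(d+\log m/\log K)$ rounds, and by Lemma~\ref{lem:chains} the levels fit in the claimed space. Our task is to spend $O(1)$ words on an average sparse stage.

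\paragraph{Return words.}
Consider a sparse stage $[a,b)$ with base $x$, and call $P[x..a)$ its \emph{separator}. The interval $[x,a)$ is covered by pieces. So every mark that the stage receives, genuine or not, is at the end of a copy of the separator. In particular, its marks are at least $2x$ apart. If the stage is run as a plain piece, it takes $O(K)$ words.

Let $o_0=a$, and let $o_1<\dots<o_k$ be all $o\in[a+x,b]$ such that the solid string $P[o-a..o)$ matches $P[0..a)$. Each $o_u$ ends a copy of the separator, so $k\le K/2$. The strings $z_u=P[o_{u-1}..o_u)$ are the \emph{return words} of the stage (compare~\cite{Durand98}). The spacing of the marks gives:
\begin{itemize}
\item[$(**)$] If $P[0..b)$ occurs at $c$, then the times in $[c+a,c+b]$ at which an occurrence of $P[0..a)$ ends are exactly $c+o_0,\dots,c+o_k$.
\end{itemize}

\paragraph{Tiers and instances.}
The $i$th \emph{tier} consists of the rounds that start with $M^i\le x<M^{i+1}$. There are at most $K$ tiers. We implement each tier so that, if it receives exactly the genuine marks, then it forwards exactly the genuine marks. The last tier then reports exactly the occurrences of $P$.

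Fix a tier. Let $g=M^i$, and let $B\le M^2g$ be the right end of its last stage. For each multiple $y$ of $B$ we run an \emph{instance} of the tier from time $y$ to time $y+2B$. The instance ignores all candidates $c<y$. It processes all the others, and it is responsible for forwarding those in $[y,y+B)$. Only $O(1)$ instances of a tier run at once. The \emph{stamp} of a time $t$ is $\floor{t/g}$. Within an instance, a stamp takes $O(\log M)$ bits. The stamps of two marks of one sparse stage differ by at least $2$.

\subsection{Speculative Stages}
In each tier, the last two sparse stages with $k\ge1$ (or all of them, if there are fewer) are run as plain pieces. The other sparse stages are \emph{speculative}. A speculative stage has one \emph{cell} $j$ for each distinct string $\zeta_j$ among its return words. We write $j_u$ for the cell of $z_u$.

Let $E$ be a large constant multiple of $K$. We draw one $2E$-wise independent hash function with $\lambda$-bit values, which takes $O(E)$ words. For a cell $j$, and for $\tau$ a stamp or the symbol $*$, let $h_{j,\tau}(S)$ be its value on the key $(j,\tau,\phi(S))$. A cell stores $h_{j,*}(\zeta_j)$, but it does not store $\phi(\zeta_j)$.

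\paragraph{Writes and hits.}
The stage maintains the fingerprint of the text since its last mark. When another mark arrives, this part of the text becomes a \emph{letter} $S$, stamped with the current stamp. If $|S|\le b-a$ and $h_{j,*}(S)=h_{j,*}(\zeta_j)$ for some cell $j$, then $S$ is \emph{written} to the first such cell. The write is \emph{false} if $S\ne\zeta_j$. It is a \emph{change} if $S$ differs from the previous letter written to $j$.

A mark at time $t$ is a \emph{hit} if the last $k$ letters were written to $j_1,\dots,j_k$, in this order. (If $k=0$, every mark is a hit.) The hit is \emph{false} if one of these writes is false. A hit creates the candidate $c=t-o_k$. The stage passes $c$ if no further mark arrives by time $c+b$ and $T[t..c+b)=P[o_k..b)$, which is tested with $\phi$. So at most one candidate is pending.

\paragraph{Alarms.}
A stage with $k\ge1$ runs two checks.
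\begin{enumerate}
\item Each cell $j$ remembers the stamp $\tau$ of its last write $S$, and the value $h_{j,\tau}(S)$. If the next write $S'$ has $h_{j,\tau}(S')\ne h_{j,\tau}(S)$, the stage raises an \emph{alarm}.
\item The letters are divided into consecutive \emph{probes}. A probe ends as soon as every cell has been written during it. Let $S_j$ be the first letter written to $j$ in the probe. At the end of the probe, the stage raises an alarm if $S_j\ne\zeta_j$ for some $j$.
\end{enumerate}
The second check compares $\sum_j\eta^j\phi(S_j)$ with the stored value $\sum_j\eta^j\phi(\zeta_j)$, for an independent random $\eta\in\F_p$. The execution in which this check is exact does not depend on $\eta$. So, by a union bound, the actual execution coincides with it with high probability.

From its first alarm on, the stage also gives its marks to a plain piece $[a,b)$, and it passes whatever that piece passes. After processing $k$ more letters the stage \emph{retires}: it still computes its writes, but it has no more hits. The writes up to retirement are \emph{logged}, as described in Section~\ref{sec:sketch}.

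Apart from the plain piece, a speculative stage needs $O(1)$ words and $O(K)$ items of $O(\lambda)$ bits. The items are the hash values, stamps and flags of the cells, the cells of the last $k$ letters, and the numbers $j_u$ and $\floor{o_u/g}$. This is $O(1)$ words in total.

\paragraph{Analysis.}
For a given stage, a \emph{potential letter} of a string is a nonempty solid substring that extends from the end of one copy of the separator to the end of another. Return words are potential letters of $P[0..B)$, and the letters of an instance are potential letters of $T[y..y+2B)$. In an instance, call $(j,\tau)$ \emph{bad} if $h_{j,\tau}$ is not injective on the set of potential letters of these two strings. Here $\tau$ is $*$ or a stamp of the instance.

\begin{lemma}\label{lem:hash}
The hash function can be drawn so that the following hold.
\begin{enumerate}
\item[(a)] For every cell $j$ and every potential letter $S\ne\zeta_j$ of $P[0..B)$, we have $h_{j,*}(S)\ne h_{j,*}(\zeta_j)$.
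\item[(b)] With high probability, every instance has fewer than $E$ bad pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $K\log m\le M$ cells overall, and an instance has at most $2M^2+3$ values of $\tau$. Each of the two strings has at most $M^2$ copies of a separator. So they have at most $M^4$ potential letters for a stage, and these do not depend on the hash function. An instance thus has at most $M^{12}$ possible collisions. If it has $E$ bad pairs, then $E$ collisions occur on $2E$ distinct keys. The probability of this is at most
\[
(M^{12}2^{-\lambda})^E\le2^{-\lambda E/2}\le n^{-25E/K},
\]
and there are $O(Kn)$ instances. Property (a) fails with probability at most $M^52^{-\lambda}\le1/2$. The preprocessing redraws the function until (a) holds, which at most doubles the probability that (b) fails.
\end{proof}

We assume (a) and (b) from now on. The next lemma shows that mistakes never destroy an occurrence.

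\begin{lemma}\label{lem:complete}
In an instance, every mark that is not genuine stands for a candidate that was created by a false hit. Moreover, let $[a,b)$ be a stage of the tier, and let $P[0..b)$ occur at $c$, where $y\le c\le y+2B-b$. Then the stage passes $c$. If the stage is sparse, then the marks it receives during $[c+a,c+b]$ are exactly those at $c+o_0,\dots,c+o_k$.
\end{lemma}
\begin{proof}
Suppose that $c$ is passed by a piece, or after a hit that is not false. Then the stage received a mark for $c$, and $T[c+a..c+b)$ matches $P[a..b)$. The marks that enter the tier are genuine, so the first statement follows.

We prove the rest by induction on the stages; it is clear for a piece of a level. Let the stage be sparse, with base $x$. By $(**)$ and induction, it receives the marks at $c+o_0,\dots,c+o_k$, and any other mark in $[c+a,c+b]$ is not genuine. Suppose that there is such a mark, for a candidate $c'$. Then $c+2x\le c'\le c+b-a$, and $c'$ was created by a false hit in a stage $[a',b')$ with $b'\le x$. So $T[c'-b'..c'+b')$ lies inside $T[c+x..c+b)=P[x..b)$.

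Consider the last false write of that hit. The letters after it have the correct lengths, so its letter ends in $(c'+a',c'+b']$. The letter has length at most $b'-a'$. Hence it lies in $T[c'-b'..c'+b')$, together with the copy of the separator that precedes it. It is therefore a potential letter of $P[0..B)$, which contradicts Lemma~\ref{lem:hash}(a).

So the marks are as claimed, and the letters between them are $z_1,\dots,z_k$. If the stage is speculative then, by Lemma~\ref{lem:hash}(a), they are written to $j_1,\dots,j_k$. If the mark at $c+a$ precedes the first alarm, then $c$ is created by a hit and passed. In all other cases a plain piece passes $c$.
\end{proof}

\begin{lemma}\label{lem:few}
In an instance, fewer than $E$ cells receive a false write, and fewer than $E$ stages raise an alarm. There are $O(K^2)$ logged changes and $O(K^2)$ false hits.
\end{lemma}
\begin{proof}
A false write to $j$ makes $(j,*)$ bad, and an alarm implies a false write in its stage. This proves the first sentence. A stage handles $k+1$ letters from its first alarm to its retirement. These letters account for $O(EK)$ changes and hits in total. In the rest of the proof we consider only the letters that precede the first alarm of their stage.

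A change among these letters makes $(j,\tau)$ bad, where $\tau$ is the stamp of the previous write to $j$. So there are fewer than $E$ such changes. A \emph{streak} is a maximal sequence of consecutive writes to one cell that are all false. It begins with a change or with the first write to the cell, so there are fewer than $2E$ streaks.

Fix a streak, and let $I$ be the interval of letters from its first write to its last. No probe is contained in $I$, since it would raise an alarm. Call the $k$ letters of a hit a \emph{window}. A window writes to every cell. If $I$ contained two disjoint windows, then a probe would end in the first, and the next probe would end no later than the second, inside $I$. So the windows inside $I$ intersect pairwise, and there are at most $k$ of them. At most $2k$ other windows meet $I$. The window of a false hit meets some streak, so there are $O(EK)$ false hits.
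\end{proof}

\subsection{The Shared Sketch}\label{sec:sketch}
We use deterministic sparse recovery, also known as Prony's method~\cite{BT88}. Let $\Delta$ be a vector over $\F_p$ whose coordinates are named by distinct nonzero elements $\iota\in\F_p$. Its \emph{sketch} consists of the sums $\sum_\iota\Delta_\iota\iota^i$ for $0\le i<2N$, and is linear in $\Delta$. If $\Delta$ has at most $N$ nonzero entries, then it is determined by its sketch. With randomized root finding~\cite{Rabin80}, it is recovered with high probability in $O(N^2)$ words and $(N\log n)^{O(1)}$ time.

An instance that has cells keeps the sketch of one vector $\Delta$, with $N=\Theta(K^2)$. The coordinates are the pairs $(j,\tau)$, where $j$ is a cell of the tier and $\tau$ is a stamp or $\infty$. Let $\mathbf e_{j,\tau}$ be the unit vectors. Initially $\Delta=-\sum_j\phi(\zeta_j)\mathbf e_{j,\infty}$, whose sketch is computed in the preprocessing. A logged write of $S$ to $j$ with stamp $\tau$ adds
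\[
\phi(S)\,(\mathbf e_{j,\tau}-\mathbf e_{j,\tau^-})
\]
to $\Delta$. Here $\tau^-$ is the stamp of the previous logged write to $j$, which the cell stores. The second term is omitted if there is no such write.

\paragraph{Snapshots.}
The vector $\Delta$ need not be sparse, so we complete copies of it to sparse vectors. A \emph{snapshot} is a copy of the sketch, taken at the end of a time step. For each cell $j$, the first later write $S$ to $j$, logged or not, adds $\phi(S)(\mathbf e_{j,\infty}-\mathbf e_{j,\tau^-})$ to the copy. Nothing else alters the copy. When every cell has done so, the snapshot is \emph{closed}. We then decode it, keep the result in place of the previous one, and take a new snapshot. The first snapshot is taken at time $y$.

Let $S_1,\dots,S_\ell$ be the logged writes to $j$ before a snapshot, with stamps $\tau_1<\dots<\tau_\ell$. Let $S_{\ell+1}$ be the closing write. Put $\tau_{\ell+1}=\infty$ and $S_{\ell+2}=\zeta_j$. The closed vector has the entry $\phi(S_i)-\phi(S_{i+1})$ at $(j,\tau_i)$ for $1\le i\le\ell+1$, and zeros at the other coordinates of $j$. So it has one nonzero entry per logged change, and at most two more per cell with a false write. By Lemma~\ref{lem:few} it can be decoded. Let $\err(j,\tau)$ be the sum of its entries at $(j,\tau')$ over all $\tau'\ge\tau$. The sum telescopes, and the stamps differ by at least $2$. Therefore
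\begin{equation}\label{eq:err}
\err(j,\tau)=\phi(S_i)-\phi(\zeta_j)\qquad\text{for }i\le\ell\text{ and }\tau\in\{\tau_i-1,\tau_i\}.
\end{equation}

\paragraph{The final test.}
Suppose that the last stage of the tier passes a candidate $c\in[y,y+B)$. If the tier has no cells, then there are no false hits and we forward $c$. Otherwise let $b^*$ be the right end of the last stage that has cells. We forward $c$ if both of the following hold.
\begin{enumerate}
\item[(i)] The most recently closed snapshot exists and was taken at time $c+b^*$ or later.
\item[(ii)] For every speculative stage that did not retire before time $c+o_k$, and every $1\le u\le k$, this snapshot has $\err(j_u,\floor{c/g}+\floor{o_u/g})=0$.
\end{enumerate}

\begin{lemma}\label{lem:final}
The instance forwards $c\in[y,y+B)$ if and only if $P[0..B)$ occurs at $c$.
\end{lemma}
\begin{proof}
For a tier without cells this is Lemma~\ref{lem:complete}, so assume that there are cells. The number $\floor{c/g}+\floor{o_u/g}$ is the stamp of $c+o_u$, or one less. Suppose that (i) holds and that a write $S$ to $j_u$ was logged at time $c+o_u$. Then, by~\eqref{eq:err}, the value tested in (ii) is zero if and only if $S=z_u$.

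Let $c$ be passed although $P[0..B)$ does not occur at $c$. By Lemma~\ref{lem:complete}, it was created by a false hit. The last false write of this hit was logged at time $c+o_u$, in cell $j_u$, for some $u$. So (i) or (ii) fails.

Now let $P[0..B)$ occur at $c$. By Lemma~\ref{lem:complete}, all stages pass $c$, and (i) implies (ii). It remains to prove (i). The stages with cells are followed by two sparse stages $[a,b)$ and $[a',b')$, with $b\le a'$, that have return words and are run as plain pieces. Let $s$ and $s'$ be the lengths of their first return words. Their bases are at least $b^*$, so $s,s'\ge b^*$. By $(**)$, $P[0..a)$ occurs at $c+s$ and $P[0..a')$ occurs at $c+s'$. Applying $(**)$ to the latter occurrence shows that $P[0..a)$ occurs at $c+s'+s$. All these occurrences end by time $c+B$.

By Lemma~\ref{lem:complete}, every cell is written during each of the disjoint time intervals $(c+s,c+s+b^*]$ and $(c+s+s',c+s+s'+b^*]$. So a snapshot is closed, and a new one is taken, during the first interval. The new one is closed by the end of the second. This proves (i).
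\end{proof}

\subsection{Proof of Theorem~\ref{thm:small}}
Correctness follows from Lemma~\ref{lem:final} by induction on the tiers.

By Lemma~\ref{lem:complete}, a piece of a level holds, in one instance, its alive candidates $c\ge y$ and some candidates created by false hits. The restriction to $c\ge y$ does not increase the number of chains, and each additional candidate increases it by at most one. By Lemmas~\ref{lem:chains} and~\ref{lem:few}, the levels take $O(d+\log m/\log K)$ words, plus $O(K^2)$ words per instance. Each speculative stage takes $O(1)$ words. In an instance, fewer than $E+2$ sparse stages run a plain piece, for $O(K^2)$ words in total. The sketches and their decoding take $O(K^4)$ words per instance. There are $O(K)$ instances at any time, so the space is
\[
O\Big(d+\frac{\log m}{\log K}+K^5\Big)=O\Big(d+\frac{\log m}{\log\log m}\Big).
\]
The work per character is polynomial in this quantity and $\log n$. Since $d<\log m$, it is $\polylog n$. \qed

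\section{The Lower Bound}
We prove Theorem~\ref{thm:lower}, writing the alphabet as $\{0,1\}$. Consider an algorithm that errs with probability at most $\delta=n^{-\gamma}$ and keeps a \emph{state} of $s$ bits between characters. We may assume that $\gamma\le1$, that $n$ is large, and that the state includes the current time, so $s\ge\log n$. The algorithm has free access to its random string $\omega$. All texts below have length at most $2m\le n$ and are padded at the end. We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information.

\paragraph{The first term.}
We adapt a reduction from~\cite{CJPS11}. Let $P\in\{0,?\}^m$ have a uniformly random set of $d$ wildcards. The text $0^i10^{m-i-1}$ matches $P$ if and only if $P[i]=\,?$. A majority vote over $O(1/\gamma)$ independent copies of the algorithm errs on this text with probability at most $1/(2m)$. So, given the random strings, the states of these copies after preprocessing determine $P$ with probability at least $1/2$. Hence $s=\Omega(\log\binom md)=\Omega(d\log\frac md)$.

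\subsection{The Hard Distribution}
For the second term we may assume that $s\le\log^2n$, and that $m$ exceeds a large constant power of $\log n$. In this section put
\[
K=\ceil{400\log^2n},\qquad\lambda=\floor{(\gamma/4)\log n},\qquad\sigma=2^\lambda.
\]
Then $s/K\le1/400$ and $\delta\le\sigma^{-4}$. Let $L$ be the largest integer with $\lambda(K+1)^{2L}<m/2$. We have $L=\Omega(\log m/\log\log n)$.

A \emph{$0$-decoy} is the empty tuple. For $\ell\ge1$, an \emph{$\ell$-block} is a pair $(y,Y)$, where $y\in\{0,1\}^\lambda$ and $Y$ is an $(\ell-1)$-decoy. An \emph{$\ell$-decoy} is a tuple $(k,j,B'_1,\dots,B'_j)$, where $1\le k,j\le K$ and the $B'_i$ are $\ell$-blocks. In a \emph{random} block or decoy, all the values $y$, $k$ and $j$ are uniform and independent.

Let $\Pi$ consist of independent random $\ell$-blocks $B_{\ell,i}$, for $1\le\ell\le L$ and $1\le i\le K$. Given $\Pi$, blocks and decoys spell strings. The string $P_0$ is empty, as is the string of the $0$-decoy. For $\ell\ge1$ let
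\begin{gather*}
\str{(y,Y)}=y\str Y,\qquad P_{\ell,i}=P_{\ell-1}\str{B_{\ell,1}}\cdots\str{B_{\ell,i}},\qquad P_\ell=P_{\ell,K},\\
\str{(k,j,B'_1,\dots,B'_j)}=P_{\ell,k-1}\str{B'_1}\;P_{\ell,k-1}\str{B'_2}\;\cdots\;P_{\ell,k-1}\str{B'_j}.
\end{gather*}
By induction, $|P_\ell|$ and the length of the string of an $(\ell+1)$-block are at most $\lambda(K+1)^{2\ell}$.

The pattern is $P_L$, followed by zeros and then $d$ wildcards, for a total length of $m$. The text is $\str{Y_L}$, where $Y_L$ is a random $L$-decoy independent of $\Pi$. For $\ell=L,\dots,1$, let $k_\ell,j_\ell$ be the first two entries of $Y_\ell$, and let $(y_\ell,Y_{\ell-1})$ be its last block. Then $\str{Y_\ell}$ is a suffix of the text. The decoy $Y_\ell$ is random, and it is independent of $\Pi$, $\omega$ and the text before this suffix. Let $S$ be the state at the end of the text.

\subsection{Proof of Theorem~\ref{thm:lower}}
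Fix $\ell$. Write $Y_\ell=(k,j,B'_1,\dots,B'_j)$, $B'_j=(y,Y)$ and $B_i=B_{\ell,i}$. We regard the $B'_i$ as the first $j$ of $K$ independent random blocks. Let $C$ consist of $\omega$, $k$, the blocks $B_{\ell',i}$ with $\ell'<\ell$, and $B_1,\dots,B_{k-1}$. Let $S_0$ be the state just before the suffix $\str{Y_\ell}$. Let $S_i$ be the state reached from $S_{i-1}$ by reading $P_{\ell,k-1}\str{B'_i}$. Then $S_i$ is a function of $(S_{i-1},C,B'_i)$, and $S=S_j$.

We first show that $y$ can be recovered with the help of $S_0$. The use of a random index $k$ is standard in round elimination~\cite{MNSW98}. That a small error probability in equality tests costs $\Omega(\log\frac1\delta)$ bits per item is the idea behind~\cite{JW13}.

\begin{lemma}\label{lem:decode}
$\mathbf H(y\mid S_j,S_0,C,j,Y)\le1+\lambda/10$.
\end{lemma}
\begin{proof}
In the \emph{planted} experiment we replace $B'_j$ by $B_k$, so that $B_k=(y,Y)$. The index $k$ is independent of $(\Pi,\omega,S_0)$. So the chain rule gives $\mathbf I(B_k;S_0\mid C)\le s/K\le1/400$. Also, $B_k$ is a random block independent of $C$. By Pinsker's inequality, the laws of $(S_0,C,j,B'_1,\dots,B'_j)$ in the original and planted experiments are at total variation distance at most $1/20$. We give a randomized decoder that finds $y$ from $V=(S_0,C,j,Y)$ and $S_j$ with error at most $3/\sigma$ in the planted experiment. Its error in the original experiment is then at most $1/10$, and Fano's inequality proves the lemma.

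In the planted experiment, let $\pi(u\mid V)$ be the conditional probability that $B_k=(u,Y)$. The decoder \emph{tries} every $u$ with $\pi(u\mid V)\ge\sigma^{-2}$. To try $u$, it samples $\Pi^u$ from the law of $\Pi$ given $V$ and $B_k=(u,Y)$. It then resumes the algorithm from $S_j$, and feeds it the part of the pattern of $\Pi^u$ that follows the prefix $P_{\ell,k}$, with zeros in place of wildcards. It \emph{accepts} $u$ if a match is reported at the last character. It outputs an accepted value, if there is one.

The value $y$ is not tried with probability at most $\sigma\cdot\sigma^{-2}$. The state $S_j$ is determined by $V$, $y$ and $B'_1,\dots,B'_{j-1}$, and given $V$ these blocks are independent of $\Pi$. So $(V,S_j,\Pi^y)$ has the same law as $(V,S_j,\Pi)$. With $\Pi$, the resumed run is a run of the algorithm on a text that ends with an occurrence. Hence $y$ is tried and rejected with probability at most $\delta$.

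For $u\ne y'$, let $f(V,y',u)$ be the probability, given $V$, that trying $u$ leads to acceptance when the last block of the decoy is $(y',Y)$. Consider a third experiment, in which $B_k=(u,Y)$ is random as before, $B'_j=(y',Y)$ for an independent uniform $y'$, and the text continues with the rest of the actual pattern. Here $V$ has the same law as in the planted experiment, and the input is independent of $\omega$. If $y'\ne u$, then a match at the last character is an error. Therefore
\[
\mathbb E_V\sum_{u\ne y'}\sigma^{-1}\pi(u\mid V)f(V,y',u)\le\delta.
\]
For a tried $u$ we have $\pi(y'\mid V)\le1\le\sigma^3\cdot\sigma^{-1}\pi(u\mid V)$. So the decoder accepts a wrong value with probability at most
\[
\mathbb E_V\sum_{u\ne y',\ u\text{ tried}}\pi(y'\mid V)f(V,y',u)\le\sigma^3\delta.
\]
Its total error is at most $1/\sigma+\delta+\sigma^3\delta\le3/\sigma$.
\end{proof}

Next, the random number $j$ of repetitions makes $S_0$ unnecessary.

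\begin{lemma}\label{lem:forget}
$\mathbf I(y;S_0\mid S_j,C,j,Y)\le1$.
\end{lemma}
\begin{proof}
The left side is at most $\mathbf I(B'_j;S_0\mid S_j,C,j)=\frac1K\sum_{i=1}^K\mathbf I(B'_i;S_0\mid S_i,C)$. The state $S_i$ is a function of $(S_{i-1},C,B'_i)$, and $B'_i$ is independent of $(S_0,S_{i-1},C)$. Hence
\[
\mathbf I(B'_i;S_0\mid S_i,C)=\mathbf I(S_0;S_i,B'_i\mid C)-\mathbf I(S_0;S_i\mid C)\le\mathbf I(S_0;S_{i-1}\mid C)-\mathbf I(S_0;S_i\mid C).
\]
The sum telescopes to at most $\mathbf H(S_0)\le s\le K$.
\end{proof}

The two lemmas give $\mathbf H(y\mid S,C,j,Y)\le2+\lambda/10\le\lambda/2$. The tuple $(\Pi,\omega,Y_{\ell-1},k_\ell,j_\ell)$ determines $(C,j,Y)$, and $y_\ell$ is uniform and independent of this tuple. Finally, $Y_\ell$ determines $Y_{\ell-1}$, $k_\ell$, $j_\ell$ and $y_\ell$. By the chain rule,
\[
s\ge\sum_{\ell=1}^L\mathbf I(S;Y_\ell\mid\Pi,\omega,Y_{\ell-1})\ge\sum_{\ell=1}^L\mathbf I(S;y_\ell\mid\Pi,\omega,Y_{\ell-1},k_\ell,j_\ell)\ge\frac{L\lambda}2=\Omega\Big(\frac{\log n\,\log m}{\log\log n}\Big).
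\]
This completes the proof of Theorem~\ref{thm:lower}. \qed

\appendix
\section{Missing Details}
\subsection{Proof of Lemma~\ref{lem:conv}}\label{app:conv}
Pad $f$ to $2^\nu=O(d+1)$ coefficients, with $\nu\ge2$. We show by induction on $k\ge1$ that $O(2^\nu)$ words and $O(\nu^{1+1/k})$ time per step suffice, with constants that depend on $k$. The lemma follows by taking $k\ge1/\varepsilon$.

Let $\mu=\max(2,\ceil{\nu^{(k-1)/k}})$. A polynomial with at most $2^\mu$ coefficients can be handled in linear space and $O(\nu)$ time per step. This is trivial for $k=1$, and it follows from the induction hypothesis for $k>1$.

Now consider a polynomial with $N$ coefficients, where $N$ is a power of two and $2^\mu<N\le2^\nu$. Let $B=N/2^\mu$. Split the polynomial and the input into blocks $f_0,f_1,\dots$ and $X_0,X_1,\dots$ of $B$ coefficients each. The part $f_0+z^Bf_1$ is handled recursively, with the same $\mu$. The remaining part of the product is $\sum_iz^{iB}g_i$, where $g_i=\sum_{u\ge2}f_uX_{i-u}$ has degree less than $2B$.

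The polynomial $g_i$ depends only on $X_0,\dots,X_{i-2}$, and it is first needed in block $i$. So we compute it while block $i-1$ arrives. We evaluate $X_{i-2}$ at the $2B$th roots of unity by a fast Fourier transform. For each root $\xi$, the value $g_i(\xi)=\sum_{u\ge2}f_u(\xi)X_{i-u}(\xi)$ is the next output of an online product with a fixed polynomial that has fewer than $2^\mu$ coefficients. An inverse transform then gives $g_i$. This uses $O(N)$ words and $O(B\nu)$ time per block, which is $O(\nu)$ per step when spread evenly.

Each recursive call divides $N$ by $2^{\mu-1}\ge2$. So the total space is $O(2^\nu)$, and the time per step is $O(\nu\cdot\nu/\mu)=O(\nu^{1+1/k})$. \qed

\end{document}
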